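# Partially hyperbolic diffeomorphisms of 3-manifolds with a smooth center bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the partially hyperbolic diffeomorphisms of closed 3-manifolds whose center bundle is $C^{3/2}$. Up to a finite lift and an iterate, they are skew products, discretized Anosov flows, or deformations of a hyperbolic automorphism of $\mathbb T^3$ along its center lines. We then classify up to $C^\infty$ conjugacy those whose three invariant bundles are smooth, which answers a question of Carrasco, Pujals and Rodriguez Hertz. We assume nothing about exponents, invariant volume, recurrence or accessibility.

## 1. Introduction

Throughout, $M$ is a closed connected 3-manifold and $f$ is a $C^\infty$ partially hyperbolic diffeomorphism of $M$. Thus there is a continuous invariant splitting into line bundles $TM=E^s\oplus E^c\oplus E^u$ such that the functions $\lambda^\sigma_n(x)=\|Df^n|E^\sigma_x\|$ satisfy, for some $n\ge1$,
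$$\lambda^s_n<\min(1,\lambda^c_n),\qquad \max(1,\lambda^c_n)<\lambda^u_n .$$
We write $E^{su}=E^s\oplus E^u$, and similarly $E^{cs}$ and $E^{cu}$. *Smooth* means $C^\infty$, and $C^{3/2}$ means $C^1$ with $\frac12$-Hölder derivative. A property holds *virtually* if it holds for a lift of a positive iterate of $f$ to a finite cover.

### Previous results

Carrasco, Pujals and Rodriguez Hertz [CPR] classified $f$ when the three bundles are smooth and the functions $\lambda^\sigma_1$ are constant, assuming transitivity or analyticity when $\lambda^c_1=1$. They asked whether smoothness alone gives a classification [CPR, Question 2]. The best answers so far each need a further hypothesis.

* Allout and Moghaddamfar [AM] keep **constant exponents**. They drop transitivity and need only a $C^1$ frame.
* Mion-Mouton [MM] assumes that the bundles are smooth, $E^{su}$ is **contact**, and **every point is nonwandering**.
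* Leguil, Xu and Zhang [LXZ] assume that $f$ **preserves a volume**. In that setting they need only that $E^{su}$ is Lipschitz and the center foliation is absolutely continuous.

Rigidity from regularity of the center alone was known for conservative maps in specific classes [AVW, Va]. Pujals conjectured a trichotomy between skew products, Anosov flows and Anosov maps (see [BW]), which is false in general [BPP]. Topological versions of it hold under recurrence assumptions when the center dynamics is neutral or quasi-isometric [BZ, EMP, Fg].

### New results

The first theorem has a hypothesis on $E^c$ only.

**Theorem 1.** *Suppose that $E^c$ is $C^r$, with $3/2\le r\le\infty$. Then one of the following holds virtually.*

* **(S)** *The center leaves are the fibers of a $C^r$ circle bundle $\pi:M\to\mathbb T^2$, and $\pi f=B\pi$ for a $C^r$ Anosov diffeomorphism $B$.*
* **(F)** *$f(x)=\varphi_{\tau(x)}(x)$, where $\varphi$ is an Anosov flow generated by a $C^r$ vector field spanning $E^c$, and $\tau>0$ is $C^r$.*
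* **(T)** *$f$ is $C^1$ conjugate (smoothly, if $r=\infty$) to a map $x\mapsto Ax+\psi(x)e_c$ of $\mathbb T^3$. Here $\psi:\mathbb T^3\to\mathbb R$, and $A\in SL_3(\mathbb Z)$ is hyperbolic with eigenvalues $0<a_s<a_c<a_u$ and eigenvectors $e_s,e_c,e_u$. The conjugacy sends $E^c,E^{cs},E^{cu}$ to the corresponding bundles of $A$.*

*The statement fails for every $r<3/2$.*

**Theorem 2.** *Suppose that $E^c$ and $E^{su}$ are smooth. Then $f$ is virtually smoothly conjugate to one of the following maps, where $B$ denotes a smooth Anosov diffeomorphism of $\mathbb T^2$.*

* **(M1)** *A hyperbolic automorphism of $\mathbb T^3$.*
* **(M2)** *A product $B\times g$ on $\mathbb T^2\times S^1$, with $g$ a smooth circle diffeomorphism.*
* **(M3)** *A map $(x,t)\mapsto(x,g(t))$ of the mapping torus $(\mathbb T^2\times\mathbb R)/\big((x,t)\sim(Bx,t-1)\big)$, with $g$ a smooth diffeomorphism satisfying $g(t+1)=g(t)+1$ and $g(t)>t$.*
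* **(M4)** *An automorphism of a principal circle bundle over $\mathbb T^2$ that covers $B$ and preserves a smooth connection whose curvature is an area form.*
* **(M5)** *The time-one map of a smooth contact Anosov flow.*

*In (M2)–(M5), $E^c$ is the direction of the last factor, the fiber or the flow. Conversely, every partially hyperbolic map of these forms has smooth $E^c$ and $E^{su}$.*

**Theorem 3.** *The bundles $E^s,E^c,E^u$ are all smooth if and only if $f$ is virtually smoothly conjugate to one of the following:*

1. *a hyperbolic automorphism of $\mathbb T^3$;*
2. *a map (M2) or (M3) with $B$ linear;*
3. *an affine automorphism of a Heisenberg nilmanifold;*
4. *a nonzero time map of an algebraic contact Anosov flow.*

The flows in item 4 are those of Ghys [Gh1], described also in [MM, §1.1]. They are given by the right action of the diagonal one-parameter subgroup on a compact manifold $\Gamma\backslash\widetilde{SL}_2(\mathbb R)$. Here $\Gamma$ is a cocompact lattice acting by $x\mapsto\gamma x\,u(\gamma)$, with $u$ a homomorphism to the diagonal subgroup.

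Theorem 3 answers [CPR, Question 2] in full. The list of [CPR] does have to be enlarged. If $g$ is $C^1$-close to $t+1$ and has a hyperbolic fixed point mod $1$, then (M3) is partially hyperbolic but is not a time map of an Anosov flow.

By Theorem 2, if $E^c$ and $E^{su}$ are smooth, then $E^{su}$ is integrable or contact, and in the contact case $f$ preserves a smooth volume. In particular, the nonwandering hypothesis of [MM] is unnecessary. For conservative maps, the regularity hypotheses of [LXZ] are weaker than those of Theorems 2 and 3, and we do not recover their regularity bootstrap.

### Method and credits

The identity $\int\operatorname{Jac}f^n=\operatorname{vol}M$ serves as a substitute for bunching. It shows that center holonomy is affine on strong leaves. The linearized center holonomy is then either hyperbolic or has a bounded orbit, and a bounded orbit produces a transverse invariant measure.

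Building transverse structures from the affine structures on strong leaves is an idea of Ghys [Gh2]. Lemma 4.1 uses Mañé's quasi-Anosov argument [Ma]. Proposition 4.2 adapts the count of homoclinic orbits in [CPR], with multipliers in place of lengths. Section 6 uses Lie brackets as in [AM] and translation numbers as in [Ha].

## 2. Preliminaries

Assume from now on that $E^c$ is $C^r$ with $r\ge3/2$. After a finite lift and an iterate, the three bundles are oriented and $f$ preserves their orientations. Let $X$ be a unit vector field spanning $E^c$ and $\varphi_t$ its flow. Let $P_t$ be the map induced by $D\varphi_t$ on $N=TM/E^c\cong E^s\oplus E^u$. The symbol $\asymp$ means equality up to a bounded factor. Replacing $f$ by $f^{-1}$ exchanges $s$ and $u$, so we prove only one of each symmetric pair of statements.

**(P1) Foliations.** The line field $E^{cu}/E^c$ is an attracting invariant section of the $C^1$ bundle $\mathbb P(N)$. The fiber contraction is $\asymp\lambda^s_n/\lambda^u_n$, while $\|(Df^n)^{-1}\|\asymp1/\lambda^s_n$. The product tends to $0$, so $E^{cu}$ is $C^1$ by the $C^r$ section theorem [HPS, §3]. Its Frobenius tensor is continuous and invariant, so it vanishes because $\lambda^s_n/(\lambda^c_n\lambda^u_n)\to0$.

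We obtain invariant $C^1$ foliations $W^{cu}$ and $W^{cs}$, subfoliated by center leaves and strong leaves. In particular, $P_t$ preserves $E^s$ and $E^u$.

An invariant foliation tangent to $E^{cu}$ or $E^{cs}$ on a closed 3-manifold has no compact leaf [RRU]. By Novikov's theorem [No, So], its leaves in the universal cover $\tilde M$ are planes, and no transversal in $\tilde M$ meets a leaf twice.

**(P2) Affine parameters** [KL, KK]. For $\sigma=s,u$ there are smooth diffeomorphisms $\Psi_x:E^\sigma_x\to W^\sigma(x)$, depending continuously on $x$ in the $C^\infty$ topology, with
$$\Psi_x(0)=x,\qquad D\Psi_x(0)=\mathrm{id},\qquad f\circ\Psi_x=\Psi_{fx}\circ Df .$$
For $y\in W^\sigma(x)$, the map $\Psi_y^{-1}\Psi_x$ is affine. So strong leaves are affine lines, and $f$ acts affinely between them.

**(P3) Strong holonomy** [PSW, Br]. Since $\dim E^c=1$, unstable holonomy between center leaves in a $cu$-leaf is $C^1$. Its derivative from $x$ to $y\in W^u(x)$ has norm $\lim_{n\to\infty}\lambda^c_{-n}(x)/\lambda^c_{-n}(y)$.

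**(P4) Volume.** If $g_n$ are $C^1$ diffeomorphisms of a closed manifold, then $\int\operatorname{Jac}g_n$ is the total volume. By Markov's inequality and Borel–Cantelli, almost every $x$ satisfies $\operatorname{Jac}g_n(x)\le n^2$ for all large $n$.

## 3. Center holonomy is affine

**Proposition 3.1.** *Center holonomy between unstable leaves in a $cu$-leaf is affine. The same holds for stable leaves in a $cs$-leaf.*

*Proof.* For a center arc $\gamma$ from $x$ to $y$, let $h_\gamma$ be its holonomy from a neighborhood of $x$ in $W^u(x)$ to $W^u(y)$. Taking derivatives in affine coordinates, put
$$\Delta(\gamma,x')=\log h_\gamma'(x')-\log h_\gamma'(x).$$
This does not depend on the affine coordinates chosen. It is $f$-invariant and additive under concatenation of arcs. Holonomies along arcs of length at most $1$ are uniformly $C^{3/2}$. So for such arcs there are $\varepsilon,C>0$ with
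$$|\Delta(\gamma,x')|\le C\,d_u(x,x')^{1/2}\quad\text{when } d_u(x,x')\le\varepsilon. \tag{1}$$

Fix $T\in[0,1]$, let $\gamma_x=\varphi_{[0,T]}(x)$, and let $d_u(x,x')\le\varepsilon$. Apply $f^{-n}$ to the strip between $\gamma_x$ and the corresponding center arc through $x'$. By bounded distortion along unstable leaves, the image has unstable width at most $C\lambda^u_{-n}(z)$ at $f^{-n}z$, for each $z\in\gamma_x$.

Cut $f^{-n}\gamma_x$ into arcs of length $1$ and at most one shorter arc. On each arc the width varies by a bounded factor. Summing (1) over these arcs gives, for large $n$,
$$|\Delta(\gamma_x,x')|\le C\sup_M(\lambda^u_{-n})^{1/2}+C\int_0^TG_n(\varphi_tx)\,dt,\qquad G_n=(\lambda^u_{-n})^{1/2}\lambda^c_{-n}. \tag{2}$$
Now
$$G_n^2\le C\,\frac{\lambda^c_{-n}}{\lambda^s_{-n}}\operatorname{Jac}f^{-n},$$
and $\lambda^c_{-n}/\lambda^s_{-n}\to0$ uniformly. Hence $G_n\to0$ in $L^2(M)$.

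The maps $\varphi_t$, $|t|\le1$, have bounded Jacobians. So the right side of (2) tends to $0$ in $L^1$ as a function of $x$. Therefore $\Delta(\gamma_x,\cdot)=0$ for almost every $x$, and by continuity for every $x$. ∎

**Corollary 3.2.** *Let $L$ be a $cu$-leaf in $\tilde M$.*

(a) *Each center leaf of $L$ meets each unstable leaf of $L$ exactly once. The center leaf through $\Psi_x(v)$ meets $W^u(\varphi_tx)$ at $\Psi_{\varphi_tx}(P_tv)$. Thus the center leaves of $L$ form an affine line.*

(b) *The stabilizer of $L$ in $\pi_1M$ is trivial or infinite cyclic. A center leaf of $M$ contained in a compact subset of a $cu$-leaf, for the leaf topology, is a circle.*

(c) *Let $G$ be a deck transformation or a lift of an iterate of $f$. If $G$ preserves every center leaf in the $cs$-leaf and in the $cu$-leaf of some point, then it preserves every center leaf of $\tilde M$.*

*Proof.* (a) By Proposition 3.1, the center foliation of $L$ is transversely affine. Since $L$ is simply connected, there is a developing submersion $L\to\mathbb R$. It is constant on center leaves and affine on unstable leaves, hence bijective on each unstable leaf. Sliding along unstable leaves retracts $L$ onto any level set. So each level set is connected and is a single center leaf. The formula holds because an affine map is determined by its 1-jet.

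(b) Unstable leaves in $M$ are lines, so the stabilizer acts freely on the line of unstable leaves of $L$. By Hölder's theorem it is abelian. It is also the fundamental group of a noncompact surface, so it is trivial or $\mathbb Z$.

If it is trivial, center leaves are properly embedded in the $cu$-leaf. If it is $\mathbb Z$, the $cu$-leaf is a flat bundle of affine lines over a circle, with the center leaves horizontal. The monodromy is an increasing affine map, and the bounded orbits of such a map are fixed points.

(c) By (a) and (P1), a $cs$-leaf and a $cu$-leaf of $\tilde M$ share at most one center leaf. So $G$ preserves all center leaves near the given point.

Let $\Omega\ne\emptyset$ be the interior of the union of the preserved center leaves. If a $cu$-leaf meets $\Omega$, then $G$ acts affinely on its line of center leaves and fixes an interval, so it acts trivially. Thus $\Omega$ is $cu$-saturated, and likewise $cs$-saturated. Its complement is then saturated by both foliations, hence open. So $\Omega=\tilde M$. ∎

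**Lemma 3.3.** *If a nontrivial deck transformation preserves every center leaf, then (S) holds.*

*Proof.* Every center leaf in $M$ is a circle whose holonomy germ has finite order. The germ preserves the two transverse foliations, so it is a product of two increasing germs of the line. It is therefore trivial.

By Reeb stability, the center leaves are the fibers of a $C^r$ circle bundle over a closed oriented surface. The splitting of $N$ descends to this surface, and $f$ induces an Anosov diffeomorphism. The surface is therefore a torus. ∎

Call a nonzero vector $v$ in $E^s$ or $E^u$ **bounded** if $\sup_{t\in\mathbb R}|P_tv|<\infty$.

## 4. The case with no bounded vector

**Lemma 4.1.** *If there is no bounded vector, then $\varphi$ is an Anosov flow. After possibly reversing $X$, its weak stable and weak unstable foliations are $W^{cs}$ and $W^{cu}$.*

*Proof.* Fix $\sigma\in\{s,u\}$ and put $q_x(t)=\log\|P_t|E^\sigma_x\|$. By compactness there is $T$ such that each $x$ has $q_x(t)>1$ for some $|t|\le T$. So for fixed $x$, every $t_0$ starts a chain $(t_j)_{j\ge0}$ with
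$$|t_{j+1}-t_j|\le T,\qquad q_x(t_j)\ge q_x(t_0)+j .$$
Such a chain tends to $+\infty$ or to $-\infty$.

If some chain tends to $+\infty$, then $q_x(t)\ge t/T-C(x)$ for $t\ge0$. Otherwise a chain starting at $t>0$ enters $[-T,0]$ after at least $t/T$ steps. Then $q_x(t)\le C-t/T$, with $C$ independent of $x$. The same alternative holds in negative time.

The closed sets
$$\Lambda^\pm=\{x: q_x(\pm t)\le C-t/T\text{ for all }t\ge0\}$$
are disjoint, as there is no bounded vector. Outside their union, $\|P_t|E^\sigma\|$ grows exponentially in both time directions. We have
$$\operatorname{Jac}\varphi_t\asymp\|P_t|E^s\|\,\|P_t|E^u\|.$$
By (P4), the other bundle would contain a bounded vector at almost every point of the open set $M\setminus(\Lambda^+\cup\Lambda^-)$. So this set is empty, and by connectedness $M=\Lambda^+$ or $M=\Lambda^-$.

Thus each of $E^s,E^u$ is uniformly contracted by $P_t$ in one time direction. The two directions are opposite because $\int\operatorname{Jac}\varphi_t$ is constant. A nonsingular flow on a closed manifold with hyperbolic linear Poincaré flow is Anosov. ∎

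**Proposition 4.2.** *If there is no bounded vector, an iterate of $f$ satisfies (F).*

*Proof.* Some basic set of $\varphi$ is not a single orbit, since $M$ is not a finite union of weak stable leaves. So there is a closed orbit $\gamma$ with a homoclinic orbit. Let $\mu_s<1<\mu_u$ be its multipliers.

The map $f$ sends closed orbits to closed orbits with the same multipliers, and only finitely many closed orbits have given multipliers. After taking an iterate, $f\gamma=\gamma$. Fix $p\in\gamma$ and $t_0$ with $\varphi_{t_0}f(p)=p$. Let $\nu_s,\nu_u>0$ be the eigenvalues of $P_{t_0}Df$ on $E^s_p,E^u_p$. Put
$$\theta=-\log\mu_u/\log\mu_s>0 .$$

By Corollary 3.2, a homoclinic orbit $\delta\ne\gamma$ meets $W^u(p)$ in a set $\{\Psi_p(\mu_u^jv)\}_{j\in\mathbb Z}$ and meets $W^s(p)$ in a set $\{\Psi_p(\mu_s^jw)\}_{j\in\mathbb Z}$. Let $m(v,w)$ be the norm on $E^u$ of the linear holonomy along $\delta$ from $\Psi_p(v)$ to $\Psi_p(w)$. Define
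$$I(v,w)=\log m(v,w)+\log|v|+\theta\log|w| .$$
One extra turn near $\gamma$ multiplies $m$ by $\mu_u$, up to a Hölder error. So for some $\epsilon>0$ and all $|v|,|w|\le1$,
$$I(\mu_u^{-1}v,w)-I(v,w)=O(|v|^\epsilon),\qquad I(v,\mu_sw)-I(v,w)=O(|w|^\epsilon).$$
Hence $I(v,w)$ has a limit $I(\delta)$ as $v,w\to0$ along $\delta$. Moreover, $I(\delta)-I(v,w)$ is uniformly bounded for $|v|,|w|\le1$.

*The sublevel sets of $I$ are finite.* Normalize $|v|\in[\mu_u^{-1},1]$ and $|w|\in[\mu_s,1]$. Let $D^u\subset W^u(p)$ and $D^s\subset W^s(p)$ be the corresponding compact sets. The flow time from $\Psi_p(v)$ to $\Psi_p(w)$ is bounded below, because $\varphi_tD^u$ approaches $\gamma$ as $t\to-\infty$ and $D^s\cap\gamma=\emptyset$. An upper bound on $I(\delta)$ bounds $m(v,w)$, and hence bounds this time from above. By transversality, only finitely many orbits go from $D^u$ to $D^s$ in bounded time.

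The orbit $f\delta$ contains $\Psi_p(\nu_uv)$ and $\Psi_p(\nu_sw)$. Its linear holonomy between these points is $R_w\circ P\circ R_v^{-1}$, where $P$ is the one for $\delta$ and both $R_v$ and $R_w$ tend to $P_{t_0}Df_p$ as $v,w\to0$. So $m(\nu_uv,\nu_sw)/m(v,w)\to1$, and
$$I(f\delta)=I(\delta)+\log\nu_u+\theta\log\nu_s .$$
Since $f$ permutes the homoclinic orbits and $I$ attains its minimum, $\log\nu_u+\theta\log\nu_s=0$.

Then $f$ permutes the finitely many minimizers, so $f^k\delta=\delta$ for some $\delta$ and $k\ge1$. This gives $\nu_u^k=\mu_u^j$ for some $j$, and therefore $\nu_s^k=\mu_s^j$.

Take a lift of $f^k$ preserving a lift $\tilde\gamma$ of $\gamma$, and compose it with the appropriate power of the deck transformation of $\tilde\gamma$. We get a lift $G$ that preserves every center leaf in the $cs$- and $cu$-leaves of $\tilde\gamma$. By Corollary 3.2(c), $G(x)=\varphi_{\tau(x)}(x)$ for a unique function $\tau$ on $\tilde M$. A center leaf of $\tilde M$ meets a small flow box in at most one plaque, by (P1), so $\tau$ is $C^r$.

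The commutator of $G$ with a deck transformation is a deck transformation preserving all center leaves. It is trivial because $\delta$ is not closed. So $\tau$ descends to $M$. Finally $Df^k=P_\tau$ on $N$. Since $f$ contracts $E^s$, the function $\tau$ has no zero and is positive. ∎

## 5. The case with a bounded vector

**Lemma 5.1.** *If $E^u$ contains a bounded vector, then $W^{cu}$ has a nonzero transverse invariant measure.*

*Proof.* For $0\ne v\in E^u_x$ and $\xi\in\mathbb R$, let $a(v,\xi)=|\partial_\xi\Psi_x(\xi v)|$. Let $b(v,\xi)$ be the derivative (P3) from $x$ to $\Psi_x(\xi v)$. For $|\xi v|\le1$ we have $a\asymp|v|$ and $b\asymp1$.

In general, $O(\log(2+|\xi v|))$ backward iterates bring $\xi v$ to norm at most $1$. Each iterate changes the following quantities by a bounded factor, so
$$b^{\pm1},\quad (a/|v|)^{\pm1},\quad d_u(x,\Psi_x(\xi v))\quad\text{are at most }(2+|\xi v|)^C. \tag{3}$$
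For $|v|\ge1$, write $v=Df^nw$ with $|w|\asymp1$ and $n\ge c\log|v|$. Then $a(v,\xi)\ge(\min\lambda^u_n)\,a(w,\xi)$. After enlarging $C$, (3) gives some $\epsilon>0$ with
$$a(v,\xi)\ge|v|^\epsilon(2+|\xi|)^{-C}\qquad(|v|\ge1). \tag{4}$$

Let $v\in E^u_x$ be bounded. By Corollary 3.2(a) and (P3), the map
$$(\xi,t)\mapsto\Psi_{\varphi_tx}(\xi P_tv)$$
is a $C^1$ parametrization of a $cu$-leaf in $\tilde M$. Its partial derivatives lie in $E^u$ and $E^c$ and have norms $a(P_tv,\xi)$ and $b(P_tv,\xi)$. Measure area in the equivalent metric that makes these two bundles orthogonal.

Suppose that $\operatorname{area}Q\le C_0\operatorname{length}\partial Q$ for all rectangles $Q=[-R,R]\times[t_0,t_1]$. Rescaling $v$ does not change this family of rectangles. Multiply the inequality by $e^{-R}$ and integrate over $R>0$. Bounding the two unstable sides by (3), we get
$$\int_{t_0}^{t_1}\mathcal I(P_tv)\,dt\le\mathcal E(|P_{t_0}v|)+\mathcal E(|P_{t_1}v|), \tag{5}$$
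where $\mathcal E$ is a finite increasing function independent of $v$, and
$$\mathcal I(w)=\int_{\mathbb R}e^{-|\xi|}\,b(w,\xi)\big(a(w,\xi)-C_0\big)\,d\xi .$$

Let $|w|$ be large. By (4), $a\ge2C_0$ on the range $|\xi|\le|w|^{\epsilon/(2C)}$, so the integrand is positive there. The subrange $|\xi|\le1/|w|$ contributes at least a fixed positive constant. By (3), the negative contribution from $|\xi|>|w|^{\epsilon/(2C)}$ tends to $0$ as $|w|\to\infty$. So there are $R_0,c>0$ such that $\mathcal I(w)\ge c$ whenever $|w|\ge R_0$.

Rescale $v$ so that $|v|>R_0$, and let $J$ be the component of $\{t:|P_tv|>R_0\}$ containing $0$. Since $v$ is bounded, (5) shows that $J$ is bounded. Applying (5) to its endpoints gives $|J|\le2\mathcal E(R_0)/c$. But $|J|\to\infty$ as we scale $v$ up, a contradiction.

So there are rectangles with $\operatorname{length}\partial Q_n/\operatorname{area}Q_n\to0$. Project their integration currents to $M$ and divide by their areas. By Stokes' theorem, any limit is a nonzero closed current directed by $W^{cu}$. Such a current is given by a transverse invariant measure [Su, Theorem I.13]. ∎

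**Lemma 5.2.** *Let $\mu$ be a nonzero transverse invariant measure for $W^{cu}$. Then either (S) holds, or $\mu$ has full support and $\|P_t|E^s\|\asymp1$ on $M\times\mathbb R$.*

*Proof.* Since there are no compact leaves, $\mu$ has no atoms. Let $\Lambda\subset M$ be its support, and put
$$m_x(\ell)=\mu\{\Psi_x(v):v\in E^s_x,\ |v|\le \ell\}.$$
This is continuous in $(x,\ell)$, vanishes at $\ell=0$, and is bounded below on $\Lambda\times\{1\}$. By Corollary 3.2(a), $m_{\varphi_tx}(\|P_t|E^s_x\|)=m_x(1)$. So $\|P_t|E^s\|$ is bounded below on $\Lambda\times\mathbb R$. Reversing time gives
$$\|P_t|E^s\|\asymp1\quad\text{on }\Lambda\times\mathbb R. \tag{6}$$

It remains to prove (S) when $\Lambda\ne M$. In that case some leaf $L\subset\Lambda$ is isolated in $\Lambda$ from one side, say the positive side. Let $\Lambda_\varepsilon$ be the set of $y\in\Lambda$ such that $\Psi_y(v)\notin\Lambda$ for all positive $v\in E^s_y$ with $|v|<\varepsilon$.

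The set $\Lambda_\varepsilon$ is closed, by transversality. Two sufficiently close points of it lie in one $cu$-plaque, since otherwise the plaque of the upper point would cross the gap of the lower one. So $\Lambda_\varepsilon$ is covered by finitely many compact plaques.

By (6), each center leaf of $L$ lies in some $\Lambda_\varepsilon$. By Corollary 3.2(b), all these leaves are circles. So the stabilizer of a lift $\tilde L$ is nontrivial, and its generator preserves every center leaf of $\tilde L$. On the line of center leaves in the $cs$-leaf of one of them, the generator acts linearly, with multiplier $1$ by (6). Corollary 3.2(c) and Lemma 3.3 give (S). ∎

**Proposition 5.3.** *If there is a bounded vector and (S) fails, then (T) holds.*

*Proof.* Apply Lemmas 5.1 and 5.2, and then apply them again with $s$ and $u$ exchanged. Both $W^{cu}$ and $W^{cs}$ have nonatomic transverse invariant measures of full support, and $\|P_t|E^\sigma\|\asymp1$ for $\sigma=s,u$.

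*Step 1: topology.* Integrating the measures gives continuous functions $\Phi^s,\Phi^u:\tilde M\to\mathbb R$, constant on $cu$-leaves and $cs$-leaves respectively. They satisfy $\Phi^\sigma(gx)=\Phi^\sigma(x)+\chi_\sigma(g)$ for homomorphisms $\chi_\sigma:\pi_1M\to\mathbb R$. Unit strong arcs have measure bounded below, so $\Phi^\sigma$ maps each $W^\sigma$-leaf homeomorphically onto $\mathbb R$.

Sliding along stable leaves retracts $\tilde M$ onto any level set of $\Phi^s$, which is therefore a single $cu$-leaf. By Corollary 3.2(a), the fibers of $\Phi=(\Phi^s,\Phi^u)$ are the center leaves. Sliding one center leaf along unstable and then stable leaves trivializes $\Phi$ as a topological line bundle over $\mathbb R^2$.

By Lemma 3.3, $\chi=(\chi_s,\chi_u)$ is injective. So $M$ is an aspherical closed 3-manifold with free abelian fundamental group, and $\pi_1M=\mathbb Z^3$. Let $A\in SL_3(\mathbb Z)$ be induced by $f$.

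Each $\chi_\sigma$ has dense image, since there are no compact leaves. A lift $\tilde f$ acts on the values of $\Phi^\sigma$ by an increasing homeomorphism normalizing this dense group of translations. This action is therefore affine. Its slope $a_\sigma$ satisfies $\chi_\sigma A=a_\sigma\chi_\sigma$, and $a_s<1<a_u$ because $f$ contracts stable arcs and $f^{-1}$ contracts unstable arcs. After adding constants, $\Phi^\sigma\tilde f=a_\sigma\Phi^\sigma$.

The kernel of $\chi$ in $\mathbb R^3$ is an irrational eigenline $\mathbb Re_c$, with eigenvalue $a_c=(a_sa_u)^{-1}$. A simple eigenvalue $1$ would have a rational eigenline, so $a_c\ne1$. The characteristic polynomial of $A$ then has no rational root and is irreducible. Hence $\mathbb Re_c$ is dense in $\mathbb T^3$, the group $\chi(\mathbb Z^3)$ is dense in $\mathbb R^2$, and every center leaf is dense in $M$.

*Step 2: regularity.* Let $v_x\in E^u_x$ be the positive unit vector, and put
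$$F_x(\xi)=\Phi^u(\Psi_x(\xi v_x))-\Phi^u(x).$$
This is a continuous function on $M\times\mathbb R$, and $F_{\varphi_tx}(\|P_t|E^u_x\|\xi)=F_x(\xi)$. Center leaves are dense and $\|P_t|E^u\|\asymp1$. So for all $x,y$ there is $p>0$ with $F_y(p\xi)=F_x(\xi)$ for all $\xi$.

Take $y=\Psi_x(\xi_0v_x)$. By (P2), there is $k>0$ with
$$F_x(\xi_0+k\xi)=F_x(\xi_0)+F_x(\xi)\quad\text{for all }\xi .$$
If $k\ne1$, setting $\xi=\xi_0/(1-k)$ gives $F_x(\xi_0)=0$, so $\xi_0=0$. Thus $F_x$ is additive, hence linear.

So $\Phi^u$ is uniformly smooth along unstable leaves, with positive derivative. It is constant on the leaves of the $C^1$ foliation $W^{cs}$, so it is a $C^1$ submersion.

If $r=\infty$, the $cs$-leaves are uniformly smooth, being flow saturations of stable leaves. Journé's lemma [Jo] says that a function uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth. So $\Phi^u$ is smooth in this case. The same statements hold for $\Phi^s$.

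*Step 3: the center coordinate.* Let $\chi_c$ be the eigencovector of $A$ for $a_c$ with $\chi_c(e_c)=1$. Choose a smooth function $\Theta$ on $\tilde M$ with $\Theta(gx)=\Theta(x)+\chi_c(g)$.

The map $(\Phi,\Theta)$ is equivariant for a lattice of $\mathbb R^3$, so it is proper. The center flow on $\tilde M$ is proper by Step 1. Hence $|\Theta(\varphi_Tx)-\Theta(x)|\to\infty$ uniformly in $x$. For large $T$, the $C^r$ function
$$\Phi^c=\frac1T\int_0^T\Theta\circ\varphi_t\,dt \tag{7}$$
therefore satisfies $X\Phi^c\ne0$.

Now $(\Phi^s,\Phi^c,\Phi^u)$ is an equivariant local diffeomorphism. It induces a covering $M\to\mathbb T^3$ that is bijective on $\pi_1$, hence a diffeomorphism. In these coordinates $f(x)=Ax+\psi(x)e_c$.

Finally, $\lambda^s_n\asymp a_s^n$ and $\lambda^u_n\asymp a_u^n$. Since $\tilde f^n-A^n$ is bounded for each $n$, the center derivative of $f^n$ has mean $a_c^n$ along each center line. Domination gives $a_s<a_c<a_u$. ∎

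Propositions 4.2 and 5.3 prove the trichotomy in Theorem 1.

**Sharpness.** Let $1\le r<3/2$. By Dirichlet's unit theorem in a totally real cubic field, there is $A\in SL_3(\mathbb Z)$ with eigenvalues $0<a_s<a_c<1<a_u$ and with $\log a_c/\log a_s$ arbitrarily close to $1$. We may therefore assume $a_ca_u^{r-1}<1$.

Let $f(x)=Ax+\eta(x)e_u$, where $\eta$ is smooth and $C^1$-small, $\eta(0)=0$ and $d\eta_0(e_u)\ne0$. The constant plane field $\langle e_c,e_u\rangle$ is invariant. In its projectivization, $E^c$ is an attracting section for $f^{-1}$ with fiber rate close to $a_c/a_u$, while $\|Df\|$ is close to $a_u$. The section theorem shows that $E^c$ is $C^r$.

The center is uniformly contracted, so no center leaf is a circle. This excludes (S) and (F). The unstable multiplier at $0$ is not $a_u$, which excludes (T). Both obstructions persist under finite lifts and iterates. This completes the proof of Theorem 1. ∎

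## 6. Proof of Theorem 2

Assume that $E^c$ and $E^{su}$ are smooth, and that $f$ is in one of the cases of Theorem 1 with $r=\infty$.

In each case $\tilde M$ is a smooth line bundle over its space $\mathcal O$ of center leaves, which is a plane. For (F) this is a theorem of Barbot and Fenley [Ba, Fe]. The plane field $E^{su}$ is a connection on this bundle, and every path in $\mathcal O$ has horizontal lifts. Indeed, in (S) and (F) the connection descends to a circle bundle, which in (F) is $\tilde M/\langle\varphi_\tau\rangle$. In (T), the horizontal lifts of constant vector fields are bounded.

Call two points equivalent if a horizontal path joins them. By the orbit theorem [Ss], each class is open or is an integral surface of $E^{su}$. Let $K\subset M$ be the union of the non-open classes. It is closed and invariant. The classes in its lift $\tilde K$ cover $\mathcal O$, so they are pairwise disjoint sections of $\tilde M\to\mathcal O$.

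The curvature of $E^{su}$ vanishes on $K$. By Frobenius' theorem, it does not vanish identically on any open class.

### 6.1. Actions on the line

**Lemma 6.1.** *Let $\rho$ be an action of $\mathbb Z^d$, $d\ge2$, on a nonempty closed set $K_0\subset\mathbb R$, with no global fixed point. Suppose that each $\rho(n)$ extends to an increasing smooth diffeomorphism of $\mathbb R$.*

(i) *There is an invariant Radon measure $\nu$ on $K_0$ such that the signed mass $\chi(n)=\nu[y,\rho(n)y)$ is a nonzero homomorphism, independent of $y\in K_0$.*

(ii) *Suppose also that an increasing homeomorphism $g$ of $K_0$ satisfies $g\rho(n)g^{-1}=\rho(An)$, where $A\in GL_d(\mathbb Z)$ has irreducible characteristic polynomial. Then $K_0=\mathbb R$ and $\chi A=a\chi$ for some $a>0$. In a smooth global coordinate, $\rho(n)$ is translation by $\chi(n)$ and $g$ is affine with slope $a$.*

*Proof.* (i) The set $K_0$ is unbounded in both directions, as an extreme point would be fixed. If each generator had a fixed point, there would be a common one. Indeed, the orbit under the next generator of a common fixed point of the previous ones converges, in one time direction, to a point fixed by all of them.

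So some generator $h=\rho(n_1)$ has no fixed point in $K_0$. Its smooth extension has none in $\mathbb R$, since it cannot preserve a gap of $K_0$. We may assume $h(y)>y$. Take an invariant probability measure on the compact set $K_0/\langle h\rangle$ and lift it to $\nu$. Invariance gives the properties of $\chi$, and $\chi(n_1)=1$.

(ii) We have $\chi(n)>0$ exactly when $\rho(n)y>y$ for all $y\in K_0$. So $A$ preserves $\{\chi>0\}$, and $\chi A=a\chi$ with $a>0$. By irreducibility, $\chi$ is injective on $\mathbb Z^d$ and takes values in $\mathbb Q(a)$. For a second generator $n_2$, the number $\chi(n_2)$ is thus an algebraic irrational. It is Diophantine by Liouville's theorem.

Fix $y\in K_0$. Restrict the smooth extension of $\rho(n_2)$ to $[y,h(y)]$, and extend this restriction so that it commutes with $h$. We get a piecewise smooth homeomorphism of the circle $\mathbb R/\langle h\rangle$, whose derivative has logarithm of bounded variation. It has rotation number $\chi(n_2)$ and preserves $K_0/\langle h\rangle$. By Denjoy's theorem for such maps [He, Ch. VI], it is minimal. So $K_0=\mathbb R$.

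The circle map is therefore smooth. By the Herman–Yoccoz theorem [He, Yo], a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. In that coordinate $\nu$ is Lebesgue measure, so $\rho$ acts by a dense group of translations. The map $g$ normalizes this group and is affine with slope $a$. ∎

### 6.2. Case (T)

Replacing $f$ by $f^{-1}$ if necessary, assume $a_c>1$. The horizontal lifts $X_s,X_u$ of $e_s,e_u$ are smooth, span $E^s,E^u$, and satisfy $f_*X_\sigma=a_\sigma X_\sigma$. By domination, a continuous center vector field $Y$ with $f_*Y=\vartheta Y$ vanishes if $0<\vartheta\le a_s$ or $\vartheta\ge a_u$.

The center fields $Z=[X_s,X_u]$ and $Y=[X_u,Z]$ have multipliers $1/a_c$ and $a_u/a_c$. Hence $[X_s,Z]=0$ and $[X_u,Y]=0$. The Jacobi identity gives $[X_s,Y]=0$.

Suppose $K=\emptyset$, so that $M$ is a single class. A center field commuting with $X_s$ and $X_u$ is then identically zero or nowhere zero. If $Y$ is nowhere zero, write $Z=zY$. Then $X_uz=1$, which is impossible on a compact manifold. So $Y=0$, and $Z$ is nowhere zero. But then $f$ multiplies the volume form dual to $(X_s,Z,X_u)$ by $a_c^{-2}\ne1$, a contradiction.

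So $K\ne\emptyset$. Identify the sections in $\tilde K$ with their intersection points with the $\tilde f$-invariant fiber $\mathbb Re_c$. The deck group acts on this closed set by restrictions of smooth maps, namely translation followed by parallel transport. There is no global fixed point, since $\mathbb Z^3$ cannot act freely and properly on a plane.

By Lemma 6.1(ii), the sections foliate $\tilde M$. The lemma also gives a smooth coordinate $z$ on the space of sections in which the deck group acts by translations and $\tilde f$ is affine. In the global coordinates $(\Phi^s,z,\Phi^u)$, the map $f$ is a hyperbolic affine map of a torus. This is (M1).

### 6.3. The curvature equation in cases (S) and (F)

Let $\alpha_0$ be the 1-form with kernel $E^{su}$ and $\alpha_0(X)=1$. Let $\omega$ be a smooth nowhere zero 2-form with kernel $E^c$. In case (S), take $\omega$ to be the pullback of an area form of $\mathbb T^2$. Write
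$$d\alpha_0=k\,\omega+\beta\wedge\alpha_0,\qquad\beta(X)=0,\qquad (f^n)^*\omega=J_n\,\omega .$$
The function $k$ is the curvature. Differentiating $(f^n)^*\alpha_0=\lambda^c_n\alpha_0$ gives
$$k=(k\circ f^n)\,J_n/\lambda^c_n,\qquad \beta=(f^n)^*\beta-d\log\lambda^c_n\ \text{ on }E^{su}. \tag{8}$$

In the following limits, $n\to+\infty$ for $v\in E^s$ and $n\to-\infty$ for $v\in E^u$. By (8), $\beta(v)=-\lim d\log\lambda^c_n(v)$. Define a continuous 1-form $j$ by
$$j(X)=0,\qquad j(v)=\lim d\log J_n(v).$$
The limit is uniform, being the sum of an exponentially convergent series.

**Lemma 6.2.** *We have $dk=k(j+\beta)$ on $E^{su}$. Consequently $K=\{k=0\}$, and on $M\setminus K$ the form $\alpha=\alpha_0/k$ satisfies $d\alpha=\omega-j\wedge\alpha$.*

*Proof.* For a unit vector $v\in E^\sigma$, $\sigma=s,u$, differentiating (8) gives
$$dk(v)=\frac{J_n}{\lambda^c_n}\,dk(Df^nv)+k\,(d\log J_n-d\log\lambda^c_n)(v).$$
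The first term is $O(J_n\lambda^\sigma_n/\lambda^c_n)$, and $\lambda^\sigma_n/\lambda^c_n$ tends to $0$ exponentially.

At almost every point, $J_n$ grows at most polynomially. In (S), this is (P4) for $B$. In (F), $J_n(x)\asymp\operatorname{Jac}\varphi_t(x)$ for a time $t$ with $|t|\asymp|n|$, and we use (P4) for $\varphi$. So the equation holds almost everywhere, and by continuity everywhere.

Along a horizontal path, $k$ therefore satisfies a linear differential equation. So $\{k=0\}$ is a union of classes, and it equals $K$. The formula for $d\alpha$ follows by substitution. ∎

### 6.4. Case (S)

Let $A\in GL_2(\mathbb Z)$ be induced by $B$. It is hyperbolic, and $B$ is topologically conjugate to it [Fr].

*Step 1: if $K\ne M$, we may choose $\omega$ so that $f^*\alpha=\alpha$ and $d\alpha=\omega$ on $M\setminus K$.*

Here $j=\pi^*j_0$ for a continuous form $j_0$ on $\mathbb T^2$. Lemma 6.2 shows that $j$ is smooth on $M\setminus K$. This set projects onto $\mathbb T^2$, so $j_0$ is smooth. Differentiating $d\alpha=\omega-j\wedge\alpha$ gives $dj\wedge\alpha=0$, so $j_0$ is closed.

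By its definition, $B^*j_0=j_0-d\log J_1$. Since $A$ is hyperbolic, $j_0=dw$ for some function $w$. Then $B$ multiplies $e^w\omega$ by a constant, which is $1$ by comparison of total areas. Replace $\omega$ by $e^w\omega$. Now $J_n=1$ and $j=0$, and the claim follows from (8) and Lemma 6.2.

We draw two consequences, both trivially true when $K=M$. The smooth vector field $V=kX$ is $f$-invariant. By Stokes' theorem, $M\setminus K$ contains no smooth section of $\pi$.

If $K=\emptyset$, then $\alpha$ is an invariant contact form with Reeb field $V$. By Stokes' theorem, all fibers have the same period. So $V$ generates a principal circle action commuting with $f$, and we have (M4).

*Step 2: if $K\ne\emptyset$, then (M2) holds virtually.*

Let $S$ be the fiber over a fixed point of $B$. Put $g=f|S$ and $K_0=K\cap S$. Parallel transport along loops gives smooth diffeomorphisms of $S$. Their restrictions to $K_0$ define an action $\rho$ of $\mathbb Z^2$ with $g\rho(n)g^{-1}=\rho(An)$.

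This action preserves a probability measure, so rotation number is a homomorphism $\mathbb Z^2\to\mathbb R/\mathbb Z$. It is $A$-invariant and thus vanishes on the finite-index invariant subgroup $(A-I)\mathbb Z^2$. If it is nonzero, pass to the corresponding cover of the base.

Now all rotation numbers vanish, so the support of the invariant measure is fixed pointwise. The set $F\subset K_0$ of global fixed points is therefore nonempty, closed and $g$-invariant. The classes through $F$ are sections of $\pi$.

Suppose that $I$ is a component of $S\setminus F$. Let $U$ be the open region swept out by horizontal paths from $I$. It is an interval bundle lying between the sections through the endpoints of $I$, so it contains a smooth section of $\pi$. By Step 1, $I$ meets $K_0$. There are two cases.

*The interval is periodic, say $g^mI=I$.* Apply Lemma 6.1(ii) on $I\cong\mathbb R$ with the matrix $A^m$. Then $U$ is a flat line bundle with translation holonomy, and $f^m$ is affine on its fibers, with slope an eigenvalue $a$ of $A^m$. Choosing a smooth section identifies $U$ with $\mathbb T^2\times\mathbb R$ so that
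$$f^m(x,z)=(B^mx,\ az+\psi(x)).$$
Since $a\ne1$, there is a continuous invariant graph. On this compact set, $\lambda^c_{mn}\asymp a^n$.

If $a>1$, domination shows that $B^m$ expands its unstable bundle everywhere at a uniform exponential rate greater than $a$. Then $h_{\rm top}(B^m)>\log a=h_{\rm top}(A^m)$, a contradiction. If $a<1$, use the inverse.

*The intervals $I_n=g^nI$, $n\in\mathbb Z$, are pairwise disjoint.* Then $\sum|I_n|<\infty$, and bounded distortion gives $(g^n)'\asymp|I_n|$ on $I$. Let $h_1,h_2$ be the parallel transports along loops representing a basis $n_1,n_2$ of $\mathbb Z^2$. Both $V|S$ and $h_i-\mathrm{id}$ vanish at the endpoints of $I_n$, so they are $O(|I_n|^2)$ on $I_n$.

Invariance of $V$ gives $V=O(|I_n|)$ on $I$ for every $n$. So $V=0$ on $I$, that is, $I\subset K_0$. Similarly,
$$\rho(A^{-n}n_i)=g^{-n}h_ig^n\longrightarrow\mathrm{id}\quad\text{on }I\text{ as }n\to\pm\infty .$$
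Let $\chi\ne0$ be given by Lemma 6.1(i) on $I$. Then $\chi A^{-n}$ is bounded for $n\in\mathbb Z$, which contradicts the hyperbolicity of $A$.

Hence $F=S$. The horizontal sections give a smooth trivialization $M=\mathbb T^2\times S$ in which $f=B\times g$. This is (M2).

### 6.5. Case (F)

*Suppose $K=\emptyset$,* so that $k$ has no zero. Write $\varphi_t^*\omega=Q_t\,\omega$. Since $Df=P_\tau$ on $N$, we have $J_1(x)=Q_{\tau(x)}(x)$. Parametrize the center leaf of $x\in\tilde M$ by $t\mapsto\varphi_tx$, and consider on it the 1-form
$$\frac{dt}{k(\varphi_tx)\,Q_t(x)} .$$
By (8), this form is invariant under $G=\varphi_\tau$. Changing $x$ within the leaf multiplies it by a constant. Normalize it to have integral $1$ from a point to its $G$-image. The dual vector field is
$$Z(x)=\left(\int_0^{\tau(x)}\frac{k(x)\,dt}{k(\varphi_tx)\,Q_t(x)}\right)X(x),$$
and $f$ is its time-one map.

This field is a smooth positive multiple of $X$, so its flow is Anosov. The flow commutes with $f$ and hence preserves $E^{su}$. It therefore preserves the contact form with kernel $E^{su}$ and value $1$ on $Z$. This is (M5).

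*Suppose $K\ne\emptyset$.* We use the following consequence of the work of Barbot and Fenley; see [BBGR] or [BM, §6.1]. If an Anosov flow on a closed 3-manifold is not orbit equivalent to the suspension of a toral automorphism, then some deck transformation translates one orbit forward and another orbit backward.

Such a transformation would send a section in $\tilde K$ to a section lying above it on one orbit and below it on the other. This is impossible, since distinct sections in $\tilde K$ are disjoint. So $\varphi$ is orbit equivalent to a suspension.

Let $\hat M$ be the associated infinite cyclic cover, with deck generator $D$. Averaging as in (7) gives a smooth function $\theta$ with $X\theta>0$ and $\theta\circ D=\theta-1$. Thus $\hat M\cong\mathbb T^2\times\mathbb R$ with vertical center leaves, and $D$ covers a diffeomorphism $B$ of $\mathbb T^2$.

The lift $\hat f=\varphi_\tau$ commutes with $D$. So $D$ induces a diffeomorphism $f'$ of the circle bundle $M'=\hat M/\langle\hat f\rangle$.

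We claim that $f'$ is partially hyperbolic, with the bundles inherited from $\hat M$. Take a compact set $C\subset\hat M$ projecting onto both $M$ and $M'$. For $p\in C$ and large $n$, there is $m\asymp n$ with $\hat f^mD^np\in C$. The map $\hat f^mD^n$ lifts both $f^m$ and $(f')^n$. Their derivatives at the projections of $p$ are therefore uniformly comparable, which proves the claim.

So $f'$ is of type (S), and its curvature vanishes somewhere. Over a fixed point of $B$, the action $\rho$ of §6.4 lifts to the fiber $\mathbb R$ of $\hat M$, where it commutes with $\hat f$. Its real translation number relative to $\hat f$ is a homomorphism $\mathbb Z^2\to\mathbb R$. This homomorphism is invariant under the hyperbolic matrix $B_*$, because $D$ commutes with $\hat f$. So it is zero.

Step 2 of §6.4 now applies to $f'$ without passing to a cover. It shows that $E^{su}$ is integrable, with trivial holonomy on the circle fiber. The holonomy on $\mathbb R$ is then trivial too, since its translation numbers vanish.

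In the resulting trivialization of $\hat M$ we have $D(x,t)=(Bx,d(t))$ and $\hat f(x,t)=(x,g(t))$, where $d$ and $g$ commute and $d(t)<t<g(t)$. A smooth change of the coordinate $t$ makes $d(t)=t-1$. This is (M3).

### 6.6. The converse

Each model has a smooth center bundle and a smooth invariant plane field transverse to it. Projection to $E^c$ along this plane field defines bounded invariant maps $E^s\to E^c$ and $E^u\to E^c$. Both vanish by domination, so the plane field is $E^{su}$. This completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 3

Assume that the three bundles are smooth, and apply Theorem 2.

In (M2)–(M4), the map $B$ has smooth stable and unstable foliations. Since $B$ is topologically conjugate to a linear map, their lifts give a smooth product structure on $\mathbb R^2$. The group $\mathbb Z^2$ acts on each factor without a global fixed point. Applying Lemma 6.1(ii) to both factors gives the classical fact that $B$ is smoothly conjugate to its linear part. This settles (M2) and (M3).

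In (M4), with $B$ linear, the curvature is an invariant area form. By transitivity it has constant density. So the horizontal lifts of the two eigenvectors of $B$, together with the generator of the circle action, form a frame spanning a Heisenberg Lie algebra. Thus $M$ is a Heisenberg nilmanifold. Since $f$ multiplies each field of the frame by a constant, it is affine.

In (M5), the strong bundles of the flow are $E^s$ and $E^u$. By Ghys's theorem [Gh1], a contact Anosov flow on a closed 3-manifold with smooth strong bundles is smoothly conjugate to an algebraic one, up to a finite cover and a constant rescaling of time.

Conversely, in each listed model the three bundles are locally spanned by linear or left-invariant vector fields, so they are smooth. ∎
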